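# Mean curvature flow of surface clusters with tetrahedral points

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove short-time existence and uniqueness of the classical mean curvature flow of a surface cluster in $\mathbb R^3$ with both triple lines and tetrahedral points. The surface tensions and mobilities may be unequal, and the initial cluster need only be $C^{1,\alpha}$. The method is that of Bahuaud and Vertman: a spectral gap on the link of the singularity gives Schauder estimates that do not require bounded second derivatives.

## 1. The problem and the result

In Mullins' model of grain growth, the interfaces of a partition of space move by mean curvature. A typical partition of $\mathbb R^3$ has triple lines, and also points where four triple lines and six faces meet. The triple bubble is a simple example. Does such a cluster have a unique classical evolution for a short time?

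### Previous results

* For planar networks, the answer is yes, by Bronsard–Reitich [BR] and Mantegazza–Novaga–Tortorelli [MNT].
* For surfaces with **triple lines but no tetrahedral points**, short-time existence is due to Freire [F] for graphs, Depner–Garcke–Kohsaka [DGK] for general clusters, and Schulze–White [SW] in any codimension.
* For general clusters there are **weak solutions**, by Brakke [B], Kim–Tonegawa [KT], Stuvard–Tonegawa [ST] and, conditionally, Laux–Otto [LO]. These results give neither uniqueness nor persistence of the junction structure. Hensel–Laux [HL] proved weak–strong uniqueness for double bubbles.
* In the **static** case, the $C^{1,\alpha}$ structure at tetrahedral points is due to Taylor [T]; see also Colombo–Edelen–Spolaor [CES].

To my knowledge, the classical problem with tetrahedral points has remained open. This account and the references are from memory.

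### Definitions

Let $\mathbf K\subset[0,\infty)^4$ be the union of the six coordinate quadrants. A *complex* is a compact Hausdorff space $K$ with charts onto open subsets of $\mathbf K$, whose transition maps are smooth up to the boundary on each quadrant.

The origin corresponds to *vertices*, and the axes to the edge set $E$. Cutting $K$ along $E$ gives compact surfaces with corners, the *faces*. Cutting $E$ at the vertices gives the *edges*. Derivatives and norms are taken separately on each closed face or edge. Each face carries a tension $\sigma>0$ and a mobility coefficient $\kappa>0$, both constant.

A *$C^{1,\alpha}$ cluster* is a continuous injection $X:K\to\mathbb R^3$ that is a $C^{1,\alpha}$ immersion on each closed face. We require that along each closed edge the three inward unit conormals are pairwise independent and satisfy Herring's condition
$$\sigma_1\nu_1+\sigma_2\nu_2+\sigma_3\nu_3=0. \tag{1}$$
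For equal tensions this is the $120^\circ$ condition.

Write $C^{k+\alpha}$ for the parabolic Hölder space $C^{k+\alpha,(k+\alpha)/2}$. A *classical solution of exponent $\alpha$* is a family of clusters $X\in C^{1+\alpha}(K\times[0,T])$ that is locally $C^{2+\alpha}$ away from the vertices and from $t=0$, and there satisfies
$$(\partial_tX)^\perp=\kappa\vec H. \tag{2}$$

At a vertex, let $e_1,\dots,e_4$ be the outgoing unit tangents of the edges, and let $\ell_{ij}\in(0,\pi)$ be the angles between them. Any three $e_i$ are independent, because the conormals are pairwise independent. The tensions determine the dihedral angles by (1), and hence the $\ell_{ij}$ by the spherical law of cosines. Let $\ell$ be the largest $\ell_{ij}$ over all vertices, and put
$$\alpha_0=\min\{1,\ \pi/\ell-1\}>0 .$$
If there are no vertices, put $\alpha_0=1$. For equal tensions, $\ell=\arccos(-1/3)$ and $\alpha_0=0.644\ldots$

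**Theorem.** *Let $X_0$ be a $C^{1,\alpha}$ cluster, where $0<\alpha<\alpha_0$.*

**(a)** *For some $T>0$ there is a classical solution $X$ of exponent $\alpha$ with $X(\cdot,0)=X_0$.*

**(b)** *For this solution, $t\mapsto X(\cdot,t)$ is $C^\infty$ from $(0,T]$ to $C^{1,\alpha}$. Thus for $t>0$ the vertices move smoothly, and the mean curvature is Hölder continuous up to the vertices. With $r$ the distance to the vertices,*
$$|\vec H|\le Ct^{(\alpha-1)/2},\qquad |D^2X|\le C\min(r,\sqrt t)^{\alpha-1}.$$

**(c)** *Two classical solutions, of any positive exponents, with the same initial image and the same $\sigma,\kappa$ have the same image for as long as both exist.*

Lowering the exponent shows that every $C^{1,\beta}$ cluster with $\beta>0$ is covered. No compatibility condition beyond (1) is needed. The theorem does not address continuation through topological changes.

### The idea taken from the source

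Bahuaud and Vertman [BV] assume that the first nonzero eigenvalue of the link exceeds the dimension of the link. They deduce Schauder estimates for Hölder exponents below the first positive indicial root minus one, without controlling the full Hessian. A contraction argument then gives a flow that preserves the singularity.

Here the link is a one-dimensional geodesic net. Their hypothesis fails with equality, because rotations give the eigenvalue $1$. We show that there is a gap above this eigenvalue. The eigenvalue itself imposes three solvability conditions at each vertex, and we write the nonlinear boundary condition so that these hold identically.

Unequal mobilities prevent separation of variables for the heat kernel, so we exploit the gap through Campanato's iteration. Determining the tangential motion from the boundary values follows [DGK]. The proof of (b) uses Angenent's parameter trick [A].

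## 2. Function spaces

We work on $K$, on a tangent cone of $X_0$, or on their edge sets, with $T\le1$. On $K$, norms are computed in a fixed finite family of compact coordinate patches that are convex in each quadrant.

From now on, $r$ on $K$ is a Lipschitz function, positive off the vertices and equal to $x_1+\dots+x_4$ in the vertex charts. On a tetrahedral cone $r=|x|$. On a cone without a vertex $r=\infty$. Put $\rho=\min(r,\sqrt t)$.

For space-time points $z,z'$, let $d=|x-x'|+|t-t'|^{1/2}$, and set
$$[f]=\sup\frac{|f(z)-f(z')|}{d^\alpha},\qquad \langle f\rangle=\sup\frac{|f(x,t)-f(x,t')|}{|t-t'|^{(1+\alpha)/2}}.$$
Define $[f]^*$ and $\langle f\rangle^*$ by inserting into these suprema, as a factor, the smaller of the two values of $\rho$. Our norms are
$$\begin{aligned}
\|f\|_{\mathbb F}&=\sup\rho^{1-\alpha}|f|+[f]^*,\\
\|\psi\|_{\mathbb B}&=\sup|\psi(\cdot,0)|+[\psi]+\|D\psi\|_{\mathbb F}+\langle\psi\rangle^*,\\
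\|W\|_{\mathbb E}&=\|W(\cdot,0)\|_{C^{1,\alpha}}+\|W_t\|_{\mathbb F}+\|D^2W\|_{\mathbb F}.
\end{aligned}$$
In the last norm, $W$ is assumed continuous on each closed face or edge, up to $t=0$. Restricting the starred seminorms to pairs with $d\le c\rho$ gives equivalent norms.

The Banach space $\mathbb E$ consists of the $\mathbb R^3$-valued maps of finite norm that are also continuous across the junctions. Its subspace $\mathbb E_0$ is defined by $W(\cdot,0)=0$.

**Lemma 1.** *We have $\langle W\rangle+\|DW\|_{\mathbb B}\le C\|W\|_{\mathbb E}$, with $C$ independent of $T$.*

*Proof.* Let $\|W\|_{\mathbb E}=1$. Integrating $|D^2W|\le r^{\alpha-1}+t^{(\alpha-1)/2}$ along segments gives
$$|DW(x,t)-DW(y,t)|\le C|x-y|^\alpha\quad\text{for }|x-y|\le2\sqrt t.$$

Let $t<t'\le2t$, $h=\sqrt{t'-t}$ and $Z=W(\cdot,t')-W(\cdot,t)$. Within the face or edge, $B_h(x)$ contains a ball of radius $ch$ on which $r\ge ch$. On that ball $|Z|\le Ch^{1+\alpha}$. The oscillation of $DZ$ on $B_h(x)$ is at most $Ch^\alpha$. Hence
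$$|DZ(x)|\le Ch^\alpha,\qquad |Z(x)|\le Ch^{1+\alpha}.$$
Dyadic summation extends these bounds to all $0\le t<t'$. Comparison with $t=0$ then gives the spatial estimate for $|x-y|>2\sqrt t$.

Finally, let $h\le c\rho(x,t)$. On $B_h(x)$ we have $|Z-h^2W_t(x,t)|\le Ch^{2+\alpha}/\rho$ and $|D^2Z|\le Ch^\alpha/\rho$. Interpolation gives $|DZ(x)|\le Ch^{1+\alpha}/\rho$, which bounds $\langle DW\rangle^*$. ∎

The product rule and Lemma 1 give
$$\begin{aligned}
\|af\|_{\mathbb F}&\le C(\sup|a|+T^{\alpha/2}[a])\|f\|_{\mathbb F},\\
\|a\psi\|_{\mathbb B}&\le C(\sup|a|+T^{\alpha/2}\|a\|_{\mathbb B})\|\psi\|_{\mathbb B}&&\text{if }\psi(\cdot,0)=0,\\
\|W\|_{\mathbb F}+\|DW\|_{\mathbb F}+\|W\|_{\mathbb B}&\le CT^{1/2}\|W\|_{\mathbb E}&&\text{if }W(\cdot,0)=0.
\end{aligned}\tag{3}$$
In the same way, for finitely many fixed smooth matrix functions $a_m(x)$,
$$\Big\|\sum a_mZ_m\Big\|\le\Big(C\sup\sum|a_m|+o(1)\Big)\max_m\|Z_m\|\qquad(T\to0). \tag{4}$$
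This holds in all three norms, assuming $Z_m(\cdot,0)=0$ for $\mathbb B$ and $\mathbb E$. The constant $C$ depends neither on the $a_m$ nor on their number. Indeed, every term containing a derivative or difference of an $a_m$ carries a positive power of $T$.

The space $\mathbb B$ is a Banach algebra. By the chain rule and Taylor's formula, composition with a smooth function is a smooth map on $\mathbb B$, bounded on bounded sets uniformly in $T$.

**Lemma 2.** *There is a time-independent linear operator $\mathcal E$ that extends continuous functions on $E$ to continuous functions on $K$. It is bounded on $\mathbb E_0$, uniformly in $T$. It preserves $C^{1+\alpha}$, and local $C^{2+\alpha}$ regularity on $\{\rho>0\}$. The same holds on the cones.*

*Proof.* Near an edge point, extend constantly in the transverse coordinate. Away from $E$, use zero. Near a vertex, on the quadrant $(x_i,x_j)$, put $s=x_i+x_j$ and
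$$\mathcal Ew=\frac{x_i}s\,w_i(s)+\frac{x_j}s\,w_j(s)=w(0)+x_im_i(s)+x_jm_j(s),$$
where $m_i(s)=\int_0^1w_i'(\theta s)\,d\theta$. Combine these extensions by a partition of unity.

Only the vertex formula needs checking. Its first form controls time derivatives and time differences. Its first spatial derivatives are sums of an $m_i$ and of the functions $w_k'-m_k$ multiplied by smooth coefficients homogeneous of degree zero. Since $w_k'-m_k$ is $C^\alpha$ and vanishes at $s=0$, these derivatives are $C^\alpha$.

The second derivatives are combinations, with coefficients of the same kind, of $w_k''(s)$ and
$$m_k'(s)=\frac{w_k'(s)-m_k(s)}s,\qquad\text{where}\quad \|m_k'\|_{\mathbb F}\le C[w_k']. \tag{5}$$
Such coefficients are bounded multipliers of $\mathbb F$, so Lemma 1 completes the proof. ∎

## 3. The tetrahedral cone

Orient an edge by a unit tangent $\tau$, and put $N_k=\tau\times\nu_k$. Then (1) is equivalent to
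$$G(DX):=\sum_k\sigma_kN_k=0.$$
The field $G$ is *odd*, meaning that it changes sign with the orientation. Near a vertex we always evaluate odd fields with all four edges oriented outward.

At a vertex, the face between edges $i$ and $j$ contributes
$$\sigma_{ij}N_{ij}=\sigma_{ij}\frac{\partial_iX\times\partial_jX}{|\partial_iX\times\partial_jX|}$$
to $G_i$, and the opposite vector to $G_j$. So every continuous, facewise $C^1$ immersion satisfies the following identities, **whether or not (1) holds**:
$$\tau\cdot G=0\ \text{ on the edges},\qquad \sum_{i=1}^4G_i=0\ \text{ at the vertices}. \tag{6}$$

Let $\Gamma$ be a tangent cone of $X_0$. It is a plane, a union of three half-planes, or a tetrahedral cone. Only finitely many occur up to congruence. Write $P$ and $Q$ for the tangential and normal projections on the faces.

For a normal field $U$ on $\Gamma$, put $u_k=U\cdot N_k$ on the three faces at an edge. Call $U$ *admissible* if $\sum\sigma_ku_k=0$ on each edge. Equivalently, there is a unique vector $U^E\perp\tau$ with $U^E\cdot N_k=u_k$ for all $k$. If $W$ is continuous, then $U=QW$ is admissible. The linearization of $G$ at $\Gamma$ in the direction $W$ is
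$$\mathcal BU=-\sum\sigma_k\nabla u_k=-\sum\sigma_k(\partial_{\nu_k}u_k)\nu_k .$$
In particular, $\mathcal BU=0$ exactly when the three conormal derivatives agree.

Now let $\Gamma$ be tetrahedral. Its link $\Gamma\cap S^2$ consists of six arcs. Parametrize the arc from $e_i$ to $e_j$ by $\theta\in[0,\ell_{ij}]$ and write $U=u_{ij}N_{ij}$, so that $u_{ji}(\theta)=-u_{ij}(\ell_{ij}-\theta)$.

The form $\int\sigma|u'|^2$ on admissible $H^1$ fields defines a self-adjoint operator in $L^2(\sigma\,d\theta)$ with compact resolvent. Its eigenvalue problem is
$$-u''=\gamma^2u,\qquad\sum_j\sigma_{ij}u_{ij}(0)=0,\qquad u_{ij}'(0)\text{ independent of }j.$$

**Lemma 3 (spectral gap).** *The only frequencies $\gamma\in[0,\pi/\ell)$ are $0$ and $1$. Both eigenspaces have dimension three. They consist of the normal parts of translations and of infinitesimal rotations, respectively.*

*Proof.* If $\gamma=0$, then $u$ is constant on each arc, and $(\sigma_{ij}u_{ij})$ is a cycle on the complete graph with four nodes. The cycle space has dimension three. Translations fill it, since the $N_{ij}$ span $\mathbb R^3$.

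If $\gamma>0$, then $v=u'$ is a nonzero continuous scalar function on the link. It solves the Kirchhoff problem
$$-v''=\gamma^2v,\qquad\sum_j\sigma_{ij}v_{ij}'(0)=0.$$
The functions vanishing at all four nodes have codimension four in the Kirchhoff form domain, and their Rayleigh quotients are at least $(\pi/\ell)^2$. By min–max, there are at most four Kirchhoff eigenvalues below $(\pi/\ell)^2$, counted with multiplicity.

The constants give the eigenvalue $0$. By (1), the functions $\omega\cdot x$ give the eigenvalue $1$ three times. So there are no others. Finally, $u=(\omega\times x)\cdot N$ is admissible and has $u'=\omega\cdot x$. ∎

Related Jacobi field computations appear in [CES]. The Kirchhoff operator on such nets is studied by Shenfeld and van Handel [SvH].

Let $\mathcal J$ be the space of fields $Q(a+\omega\times x)$. Let $\mathcal P$ be the space of admissible fields that are linear on each face.

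**Lemma 4.** *$\mathcal B$ maps $\mathcal P$ onto $\{(b_i)\in\bigoplus_ie_i^\perp:\ \sum b_i=0\}$.*

*Proof.* The map $p\mapsto(p^E(e_i))_i$ identifies $\mathcal P$ with $\bigoplus e_i^\perp$, so $\dim\mathcal P=8$. By Lemma 3, the kernel of $\mathcal B$ on $\mathcal P$ has dimension three. By the linearization of (6), the range lies in the stated space, which has dimension five. ∎

## 4. The Schauder estimate on a cone

For admissible fields on $\Gamma$, consider
$$U_t-\kappa\Delta U=f,\qquad\mathcal BU=\psi,\qquad U(\cdot,0)=0. \tag{7}$$
Here $f$ is normal, and $\psi$ is odd and orthogonal to the edges. A *weak solution* is an admissible $U\in L^2_tH^1\cap C_tL^2$ with zero initial value such that, for all admissible $\Phi\in H^1$,
$$\frac d{dt}\int\frac\sigma\kappa\,U\cdot\Phi+\int\sigma\,\nabla U\cdot\nabla\Phi=\int\frac\sigma\kappa\,f\cdot\Phi+\int_E(\tau\times\psi)\cdot\Phi^E .$$
Lions' theorem gives a unique weak solution for $L^2$ data.

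Note that $\rho^{\alpha-1}\in L^2_{\rm loc}$. So an admissible field with bounded support, zero initial value and finite $\mathbb E$-norm is the weak solution for its own data.

**Proposition 5.** *Let $f\in\mathbb F$ and $\psi\in\mathbb B$ be as above, with bounded supports and $\psi(\cdot,0)=0$. If $\Gamma$ has a vertex, assume*
$$\sum_i\psi_i(0,t)=0\quad\text{for all }t. \tag{8}$$
*Then the weak solution has the form $U=QW$, where $W\in\mathbb E_0$ depends linearly on the data, and*
$$\|U\|_{\mathbb E}+\|W\|_{\mathbb E}\le C(\|f\|_{\mathbb F}+\|\psi\|_{\mathbb B}).$$
*The constant is independent of $T$ and of the supports.*

*Proof.* Normalize the data to have norm one. Write $\Omega_R(y,t_0)=(\Gamma\cap B_R(y))\times(t_0-R^2,t_0]$, and use the scaled norms
$$\|v\|_{\Omega_R}^2=R^{-4}\iint_{\Omega_R}|v|^2,\qquad\|v\|_{B_R}^2=R^{-2}\int_{\Gamma\cap B_R}|v|^2.$$

**Step 1: away from the vertex.** On a plane or a union of three half-planes, local weak solutions satisfy
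$$\|U\|_{C^{2+\alpha}(\Omega_{1/2})}\le C\big(\|U\|_{\Omega_1}+\|f\|_{C^\alpha(\Omega_1)}+\|\psi\|_{C^{1+\alpha}(\Omega_1)}\big). \tag{9}$$
On a plane this is the interior Schauder estimate.

At an edge we use Solonnikov's theorem [So]. For a constant-coefficient parabolic system in a half-space satisfying the complementing condition, it gives a $C^{2+\alpha}$ solution, with the corresponding estimate, for compatible data with $C^\alpha$ right-hand side and $C^{2+\alpha-j}$ data in the boundary conditions of order $j$.

To check the complementing condition, take $\operatorname{Re}\lambda\ge0$ and $\xi\in\mathbb R$, not both zero. The decaying modes are $u_k=c_ke^{-\omega_ky}$, where $\omega_k=(\xi^2+\lambda/\kappa_k)^{1/2}$ has positive real part. The homogeneous boundary conditions say that $\omega_kc_k=c$ is independent of $k$ and that $c\sum\sigma_k/\omega_k=0$. Hence $c=0$.

Now cut off the data and subtract Solonnikov's solution. The remainder is a homogeneous local weak solution. Apply Caccioppoli's inequality to its difference quotients in time and along the edge, and use the equation for transverse derivatives. This bounds all its derivatives by its $L^2$ norm and proves (9).

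**Step 2: an energy estimate.** Suppose a weak solution $w$ starts from zero at time $t_0-R^2$. Suppose its data satisfy $|\psi|\le R^\alpha$ and $\|f\|_{\Omega_R(y,t_0)}\le R^{\alpha-1}$ for all $y$. Then
$$\|w\|_{\Omega_R(y,t_0)}\le CR^{1+\alpha}\quad\text{for all }y. \tag{10}$$
To see this, scale to $R=1$ and test with $\eta w$, where $\eta=e^{-|x-y|}$. The trace inequality and Young's inequality give
$$\frac d{dt}\int\frac\sigma\kappa\,\eta|w|^2\le C\int\eta(|w|^2+|f|^2)+C\int_E\eta|\psi|^2.$$
Gronwall's lemma gives (10).

Our $f$ satisfies $\|f\|_{\Omega_R(y,t_0)}\le CR^{\alpha-1}$ whenever $R\le\sqrt{t_0}$, since $|f|^2\le r^{2\alpha-2}+t^{\alpha-1}$. Also $|\psi|\le t^{\alpha/2}$. So (10) holds for $U$ itself with $R=\sqrt{t_0}$.

**Step 3: decay of homogeneous solutions at the vertex.** Fix $\beta\in(\alpha,\alpha_0)$. We claim that a homogeneous weak solution $v$ on $\Omega_1=\Omega_1(0,0)$ satisfies
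$$\inf_{p\in\mathcal J}\|v-p\|_{\Omega_R}\le CR^{1+\beta}\|v\|_{\Omega_1}\qquad(R\le1/2). \tag{11}$$

Let $\|v\|_{\Omega_1}=1$. Caccioppoli's inequality for time difference quotients bounds $v,v_t,v_{tt}$ in $L^2((-\frac14,0);H^1(B_{1/2}))$. Hence $v$ and $v_t$ are bounded in $H^1(B_{1/2})$ at each time in $[-\frac14,0]$. The embedding $H^1\subset L^{2/(1-\beta)}$ and Hölder's inequality give
$$\|v_t(\cdot,t)\|_{B_R}\le CR^{\beta-1}. \tag{12}$$

On $B_R$ write $v(\cdot,0)=h+w$. Here $w$ is the admissible weak solution of $\kappa\Delta w=v_t(\cdot,0)$ and $\mathcal Bw=0$ that vanishes on $\partial B_R$. Poincaré's inequality gives $\|w\|_{B_R}\le CR^{1+\beta}$.

The field $h$ is weakly harmonic with $\mathcal Bh=0$. Expanding it in link eigenfunctions gives $h=\sum c_jr^{\gamma_j}\varphi_j$, because finite energy excludes $\log r$ and $r^{-\gamma_j}$. By Lemma 3, the terms with $\gamma_j<1+\alpha_0$ lie in $\mathcal J$. By orthogonality, $e(R)=\inf_{p\in\mathcal J}\|v(\cdot,0)-p\|_{B_R}$ therefore satisfies
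$$e(\theta R)\le C\theta^{1+\alpha_0}e(R)+C\theta^{-1}R^{1+\beta}\qquad(0<\theta<1).$$
Fix $\theta$ with $C\theta^{\alpha_0-\beta}\le\frac12$ and iterate. This gives $e(R)\le CR^{1+\beta}$. By (12), we also have $\|v(\cdot,t)-v(\cdot,0)\|_{B_R}\le CR^{1+\beta}$ for $-R^2\le t\le0$. This proves (11).

**Step 4: decay of $U$ at the vertex.** Fix $t_0>0$. By (8) and Lemma 4, there is $p_0\in\mathcal P$ with $\mathcal Bp_0=\psi(0,t_0)$ and $|Dp_0|\le Ct_0^{\alpha/2}$. For $R\le\sqrt{t_0}$ put
$$\Psi(R)=\inf_{p\in\mathcal J}\|U-p_0-p\|_{\Omega_R(0,t_0)}.$$
Step 2 gives $\Psi(\sqrt{t_0})\le Ct_0^{(1+\alpha)/2}$.

Let $w$ start from zero at time $t_0-R^2$, with data $(f,\psi-\mathcal Bp_0)1_{B_R}$. On this cylinder $|\psi-\mathcal Bp_0|\le CR^\alpha$, so (10) applies to $w$. The field $U-p_0-p-w$ is a homogeneous solution on $\Omega_R$, so (11) applies to it after scaling. Thus
$$\Psi(\theta R)\le C\theta^{1+\beta}\Psi(R)+C\theta^{-2}R^{1+\alpha}\qquad(0<\theta\le\tfrac12).$$
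Since $\beta>\alpha$, iteration gives $\Psi(R)\le CR^{1+\alpha}$.

**Step 5: the estimate for $U$.** Let $z=(x,t_0)$ and $\rho=\rho(z)>0$. There is a time-independent, facewise affine admissible field $p$ with
$$\|U-p\|_{\Omega_{\rho/2}(z)}\le C\rho^{1+\alpha},\qquad|\psi-\mathcal Bp|\le C\rho^\alpha\ \text{ on }\Omega_{\rho/2}(z).$$
If $r(x)\ge\sqrt{t_0}/2$, take $p=0$ and use Step 2. Otherwise use Step 4 with $R=2r(x)$.

Apply the rescaled estimate (9) to $U-p$. On $\Omega_{\rho/4}(z)$ it gives
$$|U_t|+|D^2U|\le C\rho^{\alpha-1},\qquad[U_t]+[D^2U]\le C/\rho.$$
The proof of Lemma 1 shows that $U$ extends continuously to each closed face and to $t=0$, where it vanishes. Hence $\|U\|_{\mathbb E}\le C$.

**Step 6: construction of $W$.** On a plane take $W=U$. Otherwise take $W=U+P\mathcal Ew$, where $w$ is a continuous edge field whose component normal to each edge is $U^E$. Then $W=w$ on the edges, so $W$ is continuous.

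For three half-planes, take $w=U^E$. For a tetrahedral cone, let $\Theta_i$ be the orthogonal projection onto $e_i^\perp$, and set
$$a(s,t)=\Big(\sum_j\Theta_j\Big)^{-1}\sum_jU^E(se_j,t),\qquad w(se_i,t)=U^E(se_i,t)+(a(s,t)\cdot e_i)e_i.$$
By the case $\gamma=0$ of Lemma 3, the six values of $U$ at the vertex are the normal parts of a single vector. At $s=0$, both $a$ and all four values of $w$ equal that vector. So $w$ is continuous, and Lemma 2 bounds $W$. ∎

**The exponent in Proposition 5 cannot exceed $\alpha_0$ for equal tensions.** Let $\gamma=\pi/\ell$. Take symmetric coefficients $a_{12}=a_{34}=1$, $a_{13}=a_{24}=-1$ and $a_{14}=a_{23}=0$. Then
$$u_{ij}=a_{ij}r^\gamma\cos\gamma\theta$$
is admissible and harmonic, with $\mathcal BU=0$. Multiplying it by $t$ and by a radial cutoff gives a counterexample to the estimate for every $\alpha\in(\alpha_0,1)$. Its Hessian grows like $r^{-0.355\ldots}$, so the usual $C^{2+\alpha}$ linear theory fails at a tetrahedral point. I claim this sharpness only for the linear problem.

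## 5. The linear problem on $K$

### Reference maps

In a chart, a continuous facewise $C^{1,\alpha}$ function $F$ extends to the orthant by the formula
$$\sum_{i<j}F_{ij}(x_i,x_j)-2\sum_iF_i(x_i)+3F(0),$$
and from there to $\mathbb R^4$. Apply the heat semigroup of $\mathbb R^4$ to compactly supported local extensions of $X_0$, and patch with a partition of unity. The standard heat kernel bounds give a map $\bar X$, smooth for $t>0$, with
$$\bar X(\cdot,0)=X_0,\qquad(t\partial_t)^n\bar X\in\mathbb E\quad\text{for all }n\ge0. \tag{13}$$

Given a small $\varepsilon>0$, choose a smooth $X_*:K\to\mathbb R^3$ with $|DX_*-DX_0|\le\varepsilon$ and with $DX_*=DX_0$ at the vertices. One can take $\bar X$ at a small time and add small cut-off linear corrections.

Let $P_*,Q_*,\Delta_*,\tau_*$ be the projections, Laplacian and edge tangent of $X_*$. Put $S_*=\tau_*\otimes\tau_*$.

**Convention.** From now on, $C$ is independent of $\varepsilon$ and $T$. The symbol $o(1)$ refers to $T\to0$ with $\varepsilon$ fixed, and $T$ is always small depending on $\varepsilon$. For linear operators, $L_1\approx L_2$ means $\|L_1-L_2\|\le C\varepsilon+o(1)$.

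### Fixing the parametrization

Near a vertex, the four edges share the coordinate $s$. Let $0\le\chi(s)\le1$ be a cutoff equal to one near $s=0$. For edge fields define
$$(Aw)_i(s)=\frac{\chi(s)}4\sum_jw_j(s),$$
with $Aw=0$ away from the vertex charts.

On fields parallel to $\tau_*$, put $M=S_*(I-A)$. At each $s$, this is the identity minus $\chi/4$ times the Gram matrix of the four unit tangents. At the vertex, the Gram matrix has trace four and rank three, so its norm is less than four. Choose the support of $\chi$ small, depending only on $X_0$. Then for small $\varepsilon$, the inverse $M^{-1}$ is a smooth matrix function bounded by $C$.

Let $\mathcal G\subset\mathbb E_0$ be the closed subspace defined by
$$S_*(I-A)W|_E=0,\qquad P_*\big(W-\mathcal E(W|_E)\big)=0. \tag{14}$$

**Lemma 6.** *There is a linear map $\Pi:\mathbb E_0\to\mathcal G$ with $\|\Pi\|\le C$ and $Q_*\Pi=Q_*$. Moreover,*
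$$\|W\|_{\mathbb E}\le C\|Q_*W\|_{\mathbb E}\qquad(W\in\mathcal G). \tag{15}$$

*Proof.* Set
$$w=W|_E-M^{-1}S_*(I-A)W|_E,\qquad\Pi W=Q_*W+P_*\mathcal Ew.$$
The correction to $W|_E$ is parallel to $\tau_*$ and vanishes at the vertices. So $w$ is continuous and $\Pi W|_E=w$. Equations (14) follow directly. The bound on $\Pi$ follows from (4) and Lemma 2.

Now let $W\in\mathcal G$, and write $w=W|_E$ and $w^\perp=(I-S_*)w$. Summing over the three faces at an edge, we have
$$w^\perp=\Big(S_*+\sum_kQ_{*k}\Big)^{-1}\sum_kQ_{*k}W,\qquad S_*w=M^{-1}S_*Aw^\perp,\qquad W=Q_*W+P_*\mathcal Ew. \tag{16}$$
All the matrices here are smooth and bounded by $C$. So (4) and Lemma 2 give (15). ∎

### The boundary condition

We need to project $G$ onto the fixed planes $\tau_*^\perp$. Orthogonal projection would destroy the vertex identity in (6), which Proposition 5 requires. We use instead
$$\Lambda G=G-(I-A)M^{-1}S_*G .$$
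This operator has three properties.

1. $S_*\Lambda G=0$.
2. At a vertex, $\sum_i(\Lambda G)_i=\sum_iG_i$. This holds because the four components of $(I-A)\xi$ sum to zero there, for any $\xi$.
3. If $\Lambda G=0$, $G\perp\tau$ and $\sup|\tau-\tau_*|$ is small, then $G=0$. Indeed,
$$\sup|G|\le C\sup|S_*G|\le C\sup|\tau-\tau_*|\,\sup|G|.$$

Let $\mathbb Y\subset\mathbb F\times\mathbb B$ be the closed subspace of pairs $(f,\psi)$ such that $f=Q_*f$, and $\psi$ is an odd edge field with $S_*\psi=0$, $\psi(\cdot,0)=0$ and (8) at every vertex. Define
$$LW=\big(Q_*(W_t-\kappa\Delta_*W),\ \Lambda G'(DX_*)DW\big).$$
By properties 1 and 2 and the linearization of (6), $L$ maps $\mathbb E_0$ into $\mathbb Y$.

**Proposition 7.** *There is a constant $C_0$ such that, for all small $\varepsilon$ and all $T\le T(\varepsilon)$, the map $L:\mathcal G\to\mathbb Y$ is invertible and $\|L^{-1}\|\le C_0$.*

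*Proof.* Let $\tilde L$ be $L$ with $\Lambda$ omitted. Differentiating $\tau\cdot G=0$ in the direction $W$ gives
$$\tau_*\cdot G'(DX_*)DW=-\big(\tau'(DX_*)DW\big)\cdot G(DX_*).$$
Since $G(DX_0)=0$, we have $|G(DX_*)|\le C\varepsilon$. Hence $\tilde L\approx L$.

The variation of a unit normal is $-g^{ab}(N\cdot\partial_aW)\partial_bX$. So if $Q_*W=0$, the product rule reduces both components of $LW$ to lower-order terms. By (3) and Lemma 6, $L\Pi\approx L$.

*Localization.* For $z\in K$, the map $x\mapsto DX_0(z)(x-z)$, taken in a chart, identifies a neighbourhood of $z$ with a neighbourhood of $0$ in the tangent cone. Choose this neighbourhood so that $|DX_0-DX_0(z)|\le\varepsilon$ on each face, and so that its closure contains no vertex other than possibly $z$.

Take a finite subcover $O_m$ and a subordinate partition of unity $\zeta_m\ge0$. Take cutoffs $0\le\eta_m\le1$, supported in $O_m$ and equal to one near $\operatorname{supp}\zeta_m$. For small $T$, the norms on $O_m$ and on the corresponding cone are uniformly equivalent.

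Let $Q_m$ be the normal projection of that cone, and let
$$L_mW=\big((\partial_t-\kappa\Delta)Q_mW,\ \mathcal BQ_mW\big).$$
On $O_m$, both $Q_*-Q_m$ and the principal coefficients of $\tilde L-L_m$ are smooth and bounded by $C\varepsilon$. By (3), lower-order terms and commutators with cutoffs have norm $o(1)$.

*The estimate.* For $W\in\mathbb E_0$, Proposition 5 gives
$$\|Q_m\eta_mW\|\le C\|L_m(\eta_mW)\|\le C\|LW\|+(C\varepsilon+o(1))\|W\|.$$
Here (8) holds by the linearization of (6). Since
$$Q_*W=\sum\zeta_mQ_m\eta_mW+\sum\zeta_m(Q_*-Q_m)W,$$
inequality (4) gives the same bound for $\|Q_*W\|$. For $W\in\mathcal G$, use (15) and absorb the last term. This gives $\|W\|\le C_0\|LW\|$.

*Surjectivity.* Given $(f,\psi)\in\mathbb Y$, put $f_m=\eta_mQ_mf$. Let $\psi_m$ be the component of $\eta_m\psi$ orthogonal to the edges of the $m$th cone. Condition (8) is preserved, because $DX_*=DX_0$ at the vertices.

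Proposition 5 gives $W_m$ with $L_mW_m=(f_m,\psi_m)$. Put $\mathcal R(f,\psi)=\sum\zeta_mW_m$. By (3) and (4), $\|\mathcal R\|\le C$ and $\tilde L\mathcal R\approx I$. Hence $L\Pi\mathcal R\approx I$ on $\mathbb Y$, and this operator is invertible by a Neumann series. ∎

## 6. Existence and regularity

Let $X\in\mathbb E$ satisfy $X(\cdot,0)=X_0$ and $\|X\|_{\mathbb E}\le R$. In this section $o(1)$ may also depend on $R$. Lemma 1 gives $|DX-DX_*|\le\varepsilon+o(1)$, so $X$ is a facewise immersion.

Let $g$ be its induced metric and $Q$ its normal projection. In any chart, $\vec H=Qg^{ab}\partial_{ab}X$. Define
$$\mathcal N(X)=\big(Q_*Q(X_t-\kappa g^{ab}\partial_{ab}X),\ \Lambda G(DX)\big).$$

The essential point is that **$\mathcal N(X)\in\mathbb Y$ for every such $X$**. The second component vanishes at $t=0$ by (1). It satisfies (8) by (6) and property 2 of $\Lambda$.

Moreover, $\mathcal N(X)=0$ is equivalent to (1) and (2). This follows from property 3, and from the injectivity of $Q_*$ on the normal line of $X$.

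By Section 2, $\mathcal N$ is smooth. We claim that, as operators on $\mathbb E_0$,
$$\|D\mathcal N(X)-L\|\le C\varepsilon+o(1), \tag{17}$$
with $C$ independent of $R$. Applied to $Z\in\mathbb E_0$, this difference has three kinds of terms.

* Terms in $Z_t$ or $D^2Z$ on the faces, or in $DZ$ on the edges. Their coefficients have supremum at most $C\varepsilon+o(1)$ and are bounded in $\mathbb B$ as $T\to0$.
* Terms bilinear in $DZ$ and $(X_t,D^2X)$, with coefficients bounded in $C^\alpha$. Here $\sup|DZ|+T^{\alpha/2}[DZ]\le CT^{\alpha/2}\|Z\|$.
* The first-order terms of $\Delta_*$.

By (3), the first kind contributes $(C\varepsilon+o(1))\|Z\|$ and the other two contribute $o(1)\|Z\|$. This proves (17).

Fix $\varepsilon$ so small that $C\varepsilon\le1/(4C_0)$ in (17), and small enough for the other absorption arguments, including those of Section 7. We obtain:

**(∗)** *On any given closed ball about $0$ in $\mathcal G$, the map $W\mapsto W-L^{-1}\mathcal N(\bar X+W)$ has Lipschitz constant at most $1/2$, once $T$ is small enough.*

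### Proof of (a)

We have $\|\mathcal N(\bar X)\|\le C_1$, uniformly for small $T$. So the map in (∗) preserves the ball of radius $2C_0C_1$ and has a fixed point $W$. Then $X=\bar X+W\in\mathbb E$ satisfies (1) and (2). By Lemma 1 it has the regularity of a classical solution. Its conormals stay pairwise independent by continuity.

It remains to check injectivity. At a vertex, the $e_i$ satisfy a unique linear relation up to scale. Projecting it onto each $e_i^\perp$ and comparing with (1) shows that its four coefficients have the same sign. So the kernel of the linear map $DX_0:\mathbb R^4\to\mathbb R^3$ at the vertex meets the closed cone $\mathbf K-\mathbf K$ only at $0$. Hence this linear map is bi-Lipschitz on $\mathbf K$.

The tangent map is also bi-Lipschitz at edge points and at face points. By compactness, every map sufficiently $C^1$-close to $X_0$ is injective. This applies to $X(\cdot,t)$ for small $t$. ∎

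### Proof of (b)

Write $Z^\lambda(x,t)=Z(x,\lambda t)$, and let $\mathcal N_\lambda$ be $\mathcal N$ with $\kappa$ replaced by $\lambda\kappa$. After shortening the time interval, the maps $W^\lambda$ for $\lambda$ near $1$ form a bounded subset of $\mathcal G$. They satisfy
$$\mathcal N_\lambda(\bar X^\lambda+W^\lambda)=0.$$

By (13) and Taylor's formula, $\lambda\mapsto\bar X^\lambda$ is smooth in $\mathbb E$. Estimate (17) holds for $\mathcal N_\lambda$ with an extra term $C|\lambda-1|$. So for small $T$ and $\lambda$ near $1$, the displayed equation has an invertible linearization, and at most one solution in a ball containing all the $W^\lambda$ in its interior.

The implicit function theorem now shows that $\lambda\mapsto X^\lambda\in\mathbb E$ is smooth near $1$. Evaluating at a positive time gives smoothness of $t\mapsto X(\cdot,t)\in C^{1,\alpha}$.

Also, $tX_t=\partial_\lambda X^\lambda|_{\lambda=1}$ lies in $\mathbb E_0$. Lemma 1 therefore gives $|X_t|\le Ct^{(\alpha-1)/2}$. The assertions about $\vec H=\kappa^{-1}QX_t$ follow. The bound on $D^2X$ is part of $X\in\mathbb E$. ∎

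## 7. Uniqueness

We show that every classical solution can be reparametrized to lie in $\bar X+\mathcal G$.

**Lemma 8.** *Let $\tilde X$ be a classical solution of exponent $\alpha$ on a complex $\tilde K$, with initial image $X_0(K)$ and the same $\sigma,\kappa$. For small $T$, it has a reparametrization $X$ on $K$ that is a classical solution, such that $W=X-\bar X$ vanishes at $t=0$ and satisfies (14).*

*Proof.* The homeomorphism $\phi_0=\tilde X(\cdot,0)^{-1}\circ X_0$ preserves vertices, edges and faces, since these are topologically distinguished. It is a $C^{1,\alpha}$ diffeomorphism on closed faces. Extend each edge and face of $\tilde K$ slightly past its boundary, and extend $\tilde X$ in $C^{1+\alpha}$.

We will solve two equations of the local form
$$b(x)\,Y(\phi(x,t),t)=Z(x,t).$$
In each, $b$ is smooth, $Y$ and $Z$ are $C^{1+\alpha}$, the map $\phi_0$ is a solution at $t=0$, and $b\,DY$ is invertible there. The implicit function theorem gives a unique solution near $\phi_0$ for small $t$, and it is $C^{(1+\alpha)/2}$ in time. The formula
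$$D\phi=(b\,DY)^{-1}\big(DZ-(Db)Y\big)$$
shows that $\phi\in C^{1+\alpha}$. Together with $\partial_t\phi=(b\,DY)^{-1}(Z_t-bY_t)$, it shows that $\phi$ is $C^{2+\alpha}$ wherever $Y$ and $Z$ are.

*Edges.* Solve
$$S_*(I-A)(\tilde X\circ\phi-\bar X)=0.$$
Near a vertex this is, for each $s$, a system of four equations in four unknowns. Elsewhere it is a scalar equation. Up to positive speed factors, its Jacobian is $M+O(\varepsilon)$, so it is invertible.

At $s=0$, sending all four endpoints to the vertex of $\tilde K$ solves the system, because $I-A$ annihilates equal quadruples there. So $\phi(\cdot,t)$ maps vertices to vertices. Being $C^1$-close to $\phi_0$, it is a diffeomorphism on each edge. Put $w=\tilde X\circ\phi-\bar X$ on $E$.

*Faces.* Solve
$$P_*(\tilde X\circ\phi-\bar X-\mathcal Ew)=0.$$
Lemma 2 gives the required regularity, and $P_*$ is injective on the tangent planes of $X_0$. By local uniqueness, the solution agrees on the boundary with the edge map.

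For small $t$, this solution is an embedding close to $\phi_0$ that maps the boundary of the face onto the boundary of the corresponding face of $\tilde K$. It is therefore a diffeomorphism onto that face.

Equations (1) and (2) are invariant under reparametrization, so $X=\tilde X\circ\phi$ has the stated properties. ∎

**Lemma 9.** *After decreasing $T$, the map $W$ of Lemma 8 has finite $\mathbb E$-norm.*

*Proof.* For $\delta>0$, let $\|\cdot\|_\delta$ be the $\mathbb F$-norm on $\{\rho>\delta\}$, with the weight $\rho$ replaced by $\rho-\delta$. Put
$$n_\delta(W)=\|W_t\|_\delta+\|D^2W\|_\delta.$$
This is finite by local regularity. Below, $C'$ may depend on $\varepsilon$ and on the $C^{1+\alpha}$ norm of $X$, but not on $\delta$ or on small $T$.

For small $T$, the operators $A$, $M^{-1}$ and $\mathcal E$ couple only points with the same value of $\rho$. The term (5), and all terms in which a derivative falls on a smooth coefficient, are controlled by the $C^{1+\alpha}$ norm. So (16) gives
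$$n_\delta(W)\le C\,n_\delta(Q_*W)+C'. \tag{18}$$

Fix $(x_0,t_0)$ with $\rho>\delta$, and put $h=c(\rho-\delta)$ for a small fixed $c$. If $B_h(x_0)$ misses $E$, take $x_1=x_0$ and work on the backward cylinder of radius $h$. Otherwise take $x_1\in E\cap B_h(x_0)$ and work on the backward cylinder of radius $4h$ about $(x_1,t_0)$. This cylinder meets only one edge.

Let $p$ be the facewise first-order Taylor polynomial of $X(\cdot,t_0)$ at $x_1$. It parametrizes a plane, or three half-planes satisfying (1). Put
$$Z(y,s)=h^{-1-\alpha}(X-p)(x_1+hy,\ t_0+h^2s).$$
Then $\|Z\|_{C^{1+\alpha}}\le C'$ and $\|Z\|_{C^{2+\alpha}}\le C'+Cn_\delta(W)$.

Write (2) as $a(DX)(X_t,D^2X)=0$, where $a(DX)$ is a linear map depending smoothly on $DX$. Let $Q_p$ be the normal projection of $p$. The admissible field $Q_pZ$ solves the first two equations of (7), with
$$f=\big(a(Dp)-a(Dp+h^\alpha DZ)\big)(Z_s,D^2Z),\qquad\psi=G'(Dp)DZ-h^{-\alpha}G(Dp+h^\alpha DZ).$$
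Since $G(Dp)=0$, the expression for $\psi$ is a quadratic Taylor remainder. The chain rule gives
$$\|f\|_{C^\alpha}+\|\psi\|_{C^{1+\alpha}}\le C'h^\alpha\|Z\|_{C^{2+\alpha}}.$$
By (9), on the cylinder of half the radius,
$$\|Q_pZ\|_{C^{2+\alpha}}\le C'+C'T^{\alpha/2}n_\delta(W).$$

We have $|Q_*-Q_p|\le C\varepsilon+o(1)$. Scaling back and taking the supremum over $(x_0,t_0)$ therefore gives
$$n_\delta(Q_*W)\le C'+(C\varepsilon+o(1))\,n_\delta(W).$$
Insert this in (18), absorb the last term, and let $\delta\to0$. ∎

### Proof of (c)

Given two classical solutions, choose $\alpha<\alpha_0$ below both exponents. By Lemmas 8 and 9, for a short time they can be reparametrized as $\bar X+W_1$ and $\bar X+W_2$, with $W_1,W_2\in\mathcal G$.

Both $W_1$ and $W_2$ are fixed points of the map in (∗), and their norms do not increase when $T$ decreases. Hence $W_1=W_2$ for a short time.

Let $t_1$ be the supremum of the times up to which the two images agree. By continuity, they agree at $t_1$. If both solutions exist beyond $t_1$, the same argument applies starting from $t_1$, since $\alpha_0$ depends only on the tensions. This contradicts the definition of $t_1$. ∎

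## References

[A] S. Angenent, *Nonlinear analytic semiflows*, Proc. Roy. Soc. Edinburgh A 115 (1990).

[B] K. Brakke, *The Motion of a Surface by Its Mean Curvature*, Princeton, 1978.

[BR] L. Bronsard, F. Reitich, *On three-phase boundary motion and the singular limit of a vector-valued Ginzburg–Landau equation*, Arch. Ration. Mech. Anal. 124 (1993).

[BV] E. Bahuaud, B. Vertman, *Yamabe flow on manifolds with edges*, arXiv, 2011 (the source paper).

[CES] M. Colombo, N. Edelen, L. Spolaor, *The singular set of minimal surfaces near polyhedral cones*, J. Differential Geom. 120 (2022).

[DGK] D. Depner, H. Garcke, Y. Kohsaka, *Mean curvature flow with triple junctions in higher space dimensions*, Arch. Ration. Mech. Anal. 211 (2014).

[F] A. Freire, *Mean curvature motion of triple junctions of graphs in two dimensions*, Comm. Partial Differential Equations 35 (2010).

[HL] S. Hensel, T. Laux, *Weak-strong uniqueness for the mean curvature flow of double bubbles*, Interfaces Free Bound. 25 (2023).

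[KT] L. Kim, Y. Tonegawa, *On the mean curvature flow of grain boundaries*, Ann. Inst. Fourier 67 (2017).

[LO] T. Laux, F. Otto, *Convergence of the thresholding scheme for multi-phase mean-curvature flow*, Calc. Var. 55 (2016).

[MNT] C. Mantegazza, M. Novaga, V. Tortorelli, *Motion by curvature of planar networks*, Ann. Sc. Norm. Super. Pisa (5) 3 (2004).

[So] V. Solonnikov, *On boundary value problems for linear parabolic systems of differential equations of general form*, Proc. Steklov Inst. Math. 83 (1965).

[ST] S. Stuvard, Y. Tonegawa, *On the existence of canonical multi-phase Brakke flows*, Adv. Calc. Var. 17 (2024).

[SvH] Y. Shenfeld, R. van Handel, *The extremals of Minkowski's quadratic inequality*, Duke Math. J. 171 (2022).

[SW] F. Schulze, B. White, *A local regularity theorem for mean curvature flow with triple edges*, J. Reine Angew. Math. 758 (2020).

[T] J. Taylor, *The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces*, Ann. of Math. 103 (1976).
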